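\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\en}{\mathbf e}
\newcommand{\V}{\mathbf V}
\newcommand{\tv}{\mathbf t}
\newcommand{\nn}{\mathsf n}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}
\title{\bf Finite index solutions and De Giorgi's conjecture\\ for the fractional Laplacian}
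\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for $1/2<s<1$ and $3\le n\le 7$, every solution of the fractional Allen--Cahn equation in $\R^n$ with finite Morse index depends on only one variable. No energy bound is assumed. As a consequence, De Giorgi's conjecture holds for these powers of the Laplacian in all dimensions $n\le8$, with no hypothesis on the limits at infinity. In dimension three the first statement is false for the classical Laplacian. The main ingredients are the replacement of the diffuse interface by a hypersurface with pointwise control of the mean curvature, and an entropy inequality for the heat flow on it.
\end{abstract}

\section{Introduction and statement of the theorems}

Fix $1/2<s<1$, and let $W$ be a smooth double-well potential on $[-1,1]$. We assume that $W(\pm1)=W'(\pm1)=0$, that $W''(\pm1)>0$, and that the only critical point in $(-1,1)$ is $0$, with $W''(0)<0$. The model is $W(u)=\frac14(1-u^2)^2$. We consider the entire solutions of
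\begin{equation}\label{AC}
(-\Delta)^su+W'(u)=0,\qquad u:\R^n\to[-1,1].
\end{equation}
If $K$ denotes the kernel of $(-\Delta)^s$, these are the critical points of
\[
F[u,\Omega]:=\frac14\iint_{\R^{2n}\setminus(\Omega^c)^2}|u(x)-u(z)|^2K(x-z)\,dxdz+\int_\Omega W(u).
\]

Gonz\'alez \cite{G} showed that, in this range of $s$, an energy of this kind on the wall of a container produces a line tension in the $\Gamma$-limit, with a constant given by an optimal profile $g:\R\to(-1,1)$. Savin--Valdinoci \cite{SV} obtained the perimeter as the $\Gamma$-limit of the rescalings of $F$ in every dimension. One therefore expects \eqref{AC} to share the rigidity of minimal hypersurfaces. We call \emph{layer} a solution of the form $g(x\cdot e-b)$ with $|e|=1$. The conjecture of De Giorgi says that, for $n\le8$, a solution with $\partial_nu>0$ is a layer.

Such a solution is \emph{stable}, which means that
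\[
Q[\phi]:=\int|(-\Delta)^{s/2}\phi|^2+W''(u)\phi^2\ge0\qquad\text{for all }\phi\in C_c^\infty(\R^n).
\]
More generally, the \emph{Morse index} of $u$ is the supremum of the dimensions of the subspaces on which $Q$ is negative definite. The $\Gamma$-limit does not describe solutions of finite index, because their energy is not known to be of surface order and their interface may have many sheets. Our purpose is to classify them.

For $s=1$ the conjecture was proved by Ghoussoub--Gui \cite{GG} for $n=2$, by Ambrosio--Cabr\'e \cite{AC} for $n=3$, and by Savin \cite{Sa1} for $n\le8$ when $u\to\pm1$ as $x_n\to\pm\infty$. It fails for $n\ge9$ \cite{DKW1}. Very recently the stable solutions were classified in $\R^3$ \cite{CFFFS,L1}, and for $n\le7$ by Liu--Luo--Wang--Wei--Wei--Wu \cite{L2} under an energy bound and by OpenAI \cite{O} without it. Finite index solutions were then classified for $4\le n\le7$ \cite{FS,L2,LZ}. In $\R^3$ there are finite index solutions modelled on the catenoid \cite{DKW2}.

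For $1/2<s<1$ the conjecture is due to Cabr\'e--Sire \cite{CS} and Sire--Valdinoci \cite{SiV} for $n=2$, and to Cabr\'e--Cinti \cite{CC} for $n=3$. Savin \cite{Sa2} proved it for $n\le8$ under the assumption on the limits, and classified the minimizers for $n\le7$. These works classify stable solutions only in the plane. For $s=1/2$ see Cabr\'e--Sol\`a-Morales \cite{CSM} and Figalli--Serra \cite{FiS}, and for $s$ slightly below $1/2$ see \cite{CCS,CDSV,DSTV}.

Our results are the following.

\begin{thm}\label{main}
Let $1/2<s<1$ and $3\le n\le7$. A solution of \eqref{AC} with finite Morse index is either one of the constants $\pm1$ or a layer.
\end{thm}

\begin{thm}\label{DG}
Let $1/2<s<1$ and $n\le8$. A solution of \eqref{AC} with $\partial_nu>0$ is a layer.
\end{thm}

The energy estimate behind them has no upper restriction on the dimension.

\begin{thm}\label{energy}
Let $1/2<s<1$ and $n\ge3$. If $u$ solves \eqref{AC} and has finite Morse index, then $F[u,B_R(x)]\le C_uR^{n-1}$ for all $x\in\R^n$ and $R\ge1$.
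\end{thm}

Let us explain the mechanism. Two sheets at distance $d$ attract each other with a force of order $d^{-2s}$. Hence, in a stable region of size $R$, most gaps are at least of order $R^{2/(1+2s)}$. We show that the equation cannot separate the sheets so quickly. To follow a large cluster of sheets, along an interface that may bend and have necks, we let a probability measure diffuse on it and measure the multiplicity by an entropy. After integration over the scales this entropy is almost monotone (proposition \ref{entropy}). This is the main new idea, and it gives theorem \ref{energy}. It differs from the argument for $s=1$ in \cite{O,LZ}, which rests on the reach of the nodal set. Once the number of sheets is bounded and $n\le7$, the gaps obey in the limit the system of D\'avila--del Pino--Wei \cite{DPW,CDSV}, and a logarithmic test function leaves room for only one sheet. This part is inspired by the treatment of the Toda system in \cite{WW,L2}.

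Some questions are not addressed here. The proof uses $s>1/2$ at many places, and it does not say how the constant in theorem \ref{energy} depends on the index.

The paper is organized as follows. Section 2 collects known results. In section 3 we draw the first consequences of stability, and in section 4 we construct the hypersurface that replaces the interface. Section 5 contains the entropy inequalities and the proof of theorem \ref{energy}. Section 6 describes the sheets at large distances, and the last section proves theorems \ref{main} and \ref{DG}.

\section{Some background}

We set $p:=2s\in(1,2)$, $m:=n-1$ and $\alpha:=2/(1+p)$. We write $x=(x',x_n)$, and $B'_r$ is a ball of $\R^m$. The kernel is $K(z)=c_{n,s}|z|^{-n-p}$, and $\int K(z',h)\,dz'=c_s|h|^{-1-p}$. We also use $K_1(z):=(1+|z|)^{-n-p}$, which satisfies $K_1*K_1\le CK_1$. The positive constants $C,c$, including those in exponents, may change from line to line and depend on $n,s,W,u$. Solutions have bounded derivatives of all orders, so their translates converge along subsequences to solutions.

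\begin{thm}[\cite{CS,SiV}]\label{2D}
Equation \eqref{AC} has a unique increasing solution $g$ on $\R$ with $g(0)=0$ and $g(\pm\infty)=\pm1$, and $g'>0$. A stable solution in $\R^2$ is a monotone function of one variable.
\end{thm}

Stability passes to limits and survives the removal of a dummy variable, and the constant $0$ is unstable. Thus a stable solution that depends on at most two variables is $\pm1$ or a layer.

\begin{thm}[theorem 1.1 in \cite{Sa2}]\label{savin}
Let $u$ minimize $F$ in every ball. If $\{u=0\}\cap B_{R_j}$ lies in a slab $\{|x\cdot e_j|\le o(R_j)\}$ for some $R_j\to\infty$, then $u$ depends on only one variable.
\end{thm}

\begin{thm}[\cite{Wi}, see also \cite{TW}]\label{wick}
Let $\V$ be a stationary integral $m$-varifold in an open subset of $\R^{m+1}$, $m\le6$, whose regular part is stable. If no tangent cone is supported on three or more half-hyperplanes with a common boundary, then the support of $\V$ is a smooth embedded hypersurface.
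\end{thm}

We will also use the Michael--Simon inequality and Allard's compactness theorem for integral varifolds \cite{Si}.

Let $U(x,y)$ be the Caffarelli--Silvestre extension of $u$ \cite{CaS}. It solves $\dv(y^{1-p}\nabla U)=0$ for $y>0$, with $-d_s\lim_{y\to0}y^{1-p}U_y=(-\Delta)^su$, and its Poisson kernel is comparable to $y^p(y+|x|)^{-n-p}$. Define on $\R^n$
\[
\en:=\frac{d_s}2\int_0^\infty y^{1-p}|\nabla U|^2dy+W(u),\qquad
M:=d_s\int_0^\infty y^{1-p}\nabla_xU\otimes\nabla_xU\,dy,
\]
together with the stress $T:=\en I-M$ and the discrepancy $\xi:=\tr M-\en$. With $(\curl M)_{ijk}:=\partial_kM_{ij}-\partial_jM_{ik}$, an integration by parts in $y$ gives
\begin{equation}\label{stress}
\dv T=0,\qquad \partial_k\xi=(\curl M)_{iik}.
\end{equation}
If $\psi$ is affine and we test $\dv T=0$ in $B_r$ with $\psi x+\frac12(r^2-|x|^2)\nabla\psi$, we obtain
\begin{equation}\label{mono}
\frac d{dr}\Big(r^{-m}\int_{B_r}\psi\en\Big)=r^{-m-2}\int_{\partial B_r}\psi\,x\cdot Mx-r^{-m-1}\int_{B_r}\psi\xi .
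\end{equation}

For the layer $g(x_n)$ we have $T_{nn}=0$, so the surface tension is $\sigma:=\int\en\,dx_n=\int M_{nn}\,dx_n$. The extension is critical under dilations of $y$, so its horizontal derivative carries the fraction $s$ of the Dirichlet energy. Therefore
\begin{equation}\label{sigma}
\sigma=\frac{c_s}{2(p-1)}\iint g'(h)g'(h')|h-h'|^{1-p}
=\frac12\iint g'(h)g'(h+z_n)z_1^2K(z)\,dzdh,
\end{equation}
where we used $(p-1)\int z_1^2K\,dz'=z_n^2\int K\,dz'$. Finally we put
\[
\Theta(x,r):=\frac1{\sigma|B'_r|}\int_{B_r(x)}\en .
\]

\section{Estimates for the transition set}

From here to the end of section \ref{s:main}, $n\ge3$ and $u$ is a solution of finite index that is neither $\pm1$ nor a layer. Choose a $Q$-orthogonal basis $\phi_i$ of a maximal negative subspace, with $Q[\phi_i]=-1$. Then $Q[\phi]\ge-\sum Q(\phi,\phi_i)^2$ and $|Q(\phi,\phi_i)|\le C\int|\phi|K_1$. Hence
\begin{equation}\label{stab}
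Q[\phi]\ge-C\int\phi^2K_1\qquad\text{for }\phi\in H^s(\R^n).
\end{equation}
This is all we will use. In particular $u\not\equiv0$, and limits of translates by points going to infinity are stable.

Fix $\delta_0$ such that $W''\ge c$ on the \emph{wells} $\{1-\delta_0\le|t|\le1\}$. The \emph{transition set} $S$ consists of the points at distance at most $1$ from $\{|u|\le1-\delta_0\}$. We write $d_S:=\dist(\cdot,S)$.

\begin{lemma}\label{decay}
Every directional derivative $w$ of $u$ satisfies
\begin{equation}\label{res}
|w|+|\nabla w|\le CK_1*(|w|1_S).
\end{equation}
Moreover $|\nabla_xU|\le C(1+y+d_S)^{-1}$, $\en\le C(1+d_S)^{-p}$ and $W(u)\le C(1+d_S)^{-2p}$. The set $S$ is unbounded.
\end{lemma}

\begin{proof}
Kato's inequality gives $((-\Delta)^s+c)|w|\le C|w|1_S$, so $|w|\le C\mathsf G*(|w|1_S)$, where $\mathsf G$ is the resolvent kernel. A high convolution power of $\mathsf G$ is bounded by $CK_1$, and iterating we get the bound for $w$. The bound for $\nabla w$ follows from the linearized equation and $|\nabla\mathsf G|*K_1\le CK_1$.

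In particular $|\nabla u|+|D^2u|\le C(1+d_S)^{-p}$. Use this in $B_{d_S(x)/2}(x)$, and $|u|\le1$ outside. The Poisson formula then gives the bound for $\nabla_xU$, and $|y^{1-p}U_y|\le C(1+y+d_S)^{-p}$. The other bounds follow, since $W\le C(W')^2$ on the wells.

If $S$ were bounded, \eqref{res} would give $u\mp1\in H^1$ and $\en\in L^1$. Then $0=\int\tr T\ge(n-2)\int\en$, so $u=\pm1$.
\end{proof}

We assume $0\in S$. Since no limit of translates of $u$ is a constant in $(-1,1)$, there is $L_0$ with $\int_{B_{L_0}(z)}|\nabla u|\ge c$ for all $z\in S$. Define the bounded functions
\[
\Gamma_0(x):=\int\big(|\nabla u(x)||\nabla u(z)|-\nabla u(x)\cdot\nabla u(z)\big)K(x-z)\,dz,\qquad \Gamma(x):=\int_{B_{L_0}(x)}\Gamma_0 .
\]
Note that $\Gamma(z)\le C\int_{B_1(z)}\Gamma$. Thus integrals of $\Gamma$ over $\{u=0,\ |\nabla u|\ge c\}$ are controlled by integrals over $S$. Taking $\phi=\eta|\nabla u|$ in \eqref{stab} and using the linearized equation, we get
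\begin{equation}\label{SZ}
\int\Gamma_0\eta^2\le\frac12\iint(\eta(x)-\eta(z))^2|\nabla u(x)||\nabla u(z)|K(x-z)+C\int\eta^2|\nabla u|^2K_1 .
\end{equation}
The same holds with $\nabla':=\nabla_{x'}$ in place of $\nabla$. We denote the corresponding functions by $\Gamma_0'$ and $\Gamma'$.

We may also estimate $Q[\eta|\nabla u|]$ by the energy of the extension $\eta(x)|\nabla_xU|$, as in \cite{SiV}. Since $\sum(U_{ik}U_j-U_{ij}U_k)^2=2|\nabla_xU|^2\big(|D_x^2U|^2-|\nabla_x|\nabla_xU||^2\big)$, the Cauchy--Schwarz inequality in $y$ yields
\begin{equation}\label{curl}
\int\frac{|\curl M|^2}{2\tr M}\,\eta^2\le\int|\nabla\eta|^2\tr M+C\int\eta^2K_1 .
\end{equation}

\subsection{A Hardy inequality}

\begin{lemma}\label{gamma}
Let $z\in S$.
\begin{itemize}
\item[i.] Given $\delta>0$, if $\Gamma(z)$ is small enough then $u$ is \emph{$\delta$-close to a layer at $z$}, that is, within $\delta$ of a layer in $C^2(B_{1/\delta}(z))$.
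\item[ii.] For $r\ge1$,
\[
\int_{B_r(z)}|\nabla u|\le2|B'_r|+Cr^{n+p}\Gamma(z),\qquad |S\cap B_r(z)|\le Cr^m(1+r^{1+p}\Gamma(z)).
\]
\item[iii.] Suppose $|\nabla u(z)|\ge c$, and let $\nu:=\nabla u/|\nabla u|$. Then $|\nabla\nu(z)|^2\le C\Gamma(z)$. If $\tv\perp\nu(z)$ is a unit vector and $|x-z|\le C(1+d_S(x))$, then
\[
|\partial_\tv U(x,y)|^2\le C\ell^{p-1}\Gamma(z),\qquad \ell:=1+y+|x-z|.
\]
\end{itemize}
\end{lemma}

\begin{proof}
If $\Gamma(z_j)\to0$, the gradient of a limit of $u(z_j+\cdot)$ has a fixed direction. This limit is not constant, and it is stable because we can translate it along its level sets. So it is a layer, which proves \emph{i}.

Averaging over $B_{L_0}(z)$ against $|\nabla u|$, we find a unit vector $e$ with
\begin{equation}\label{tilt}
\int|\nabla u|\,|\nu-e|^2K_1(\cdot-z)\le C\Gamma(z).
\end{equation}
Since $\int_{B_r}\partial_eu\le2|B'_r|$, this gives \emph{ii}.

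For $\tv\perp e$, \eqref{res} and \eqref{tilt} give $|\partial_\tv u(z)|+|\nabla\partial_\tv u(z)|\le C\sqrt{\Gamma(z)}$. This bounds $\nabla\nu(z)$ and $\nu(z)\wedge e$, so it suffices to prove the last claim for $\tv\perp e$. By lemma \ref{decay} we may assume $\Gamma(z)\le\ell^{-1-p}$. From \eqref{res} and the Poisson formula,
\[
|\partial_\tv U(x,y)|\le C\ell^p\int_S|\partial_\tv u|\,(\ell+|\cdot-z|)^{-n-p}\le C\ell^p\,\Gamma(z)^{1/2}\ell^{-(1+p)/2},
\]
where the last step is Cauchy--Schwarz with \eqref{tilt} and \emph{ii}.
\end{proof}

\begin{lemma}\label{hardyS}
For $\eta\in L^2(S)$,
\begin{equation}\label{H}
\int_S\Gamma\eta^2\le C\cD_S[\eta],\qquad \cD_S[\eta]:=\iint_{S\times S}(\eta(x)-\eta(z))^2K_1(x-z)+\int_S\eta^2K_1 .
\end{equation}
For every ball of radius $r\ge1$,
\begin{equation}\label{apriori}
|S\cap B_r|\le Cr^{m+\frac{p-1}2},\qquad \int_{S\cap B_r}\Gamma\le C\int_{S\cap B_{2r}}(r^{-2}+K_1).
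\end{equation}
\end{lemma}

\begin{proof}
Let $k:=K_1*1_S$ and $\tilde\eta:=K_1*(\eta1_S)/k$. As $\log K_1$ is Lipschitz,
\[
|\tilde\eta(x)-\tilde\eta(\bar x)|^2\le C\min\{1,|x-\bar x|^2\}\iint_{S\times S}(\eta(z)-\eta(\bar z))^2\,\frac{K_1(x-z)K_1(\bar x-\bar z)}{k(x)k(\bar x)}\,dzd\bar z.
\]
Insert $\tilde\eta$ in \eqref{SZ}. Since $|\nabla u|\le Ck$, the right hand side is at most $C\cD_S[\eta]$. So is $\int_S\int_{B_{L_0}(z)}(\eta(z)-\tilde\eta(x))^2dxdz$, and \eqref{H} follows.

We now argue in the spirit of \cite{CSV,FiS}. Let $n(r):=\sup_xr^{-m}|S\cap B_r(x)|$ and suppose $n(r)\le Cr^\kappa$, which is true for $\kappa=1$. If $n(r)$ is large, cut an almost extremal ball into cubes of diameter $\ell=C'r/n(r)$, with $C'$ large. At least half of its mass lies in cubes of mass at least $cC'\ell^m$, and there $\Gamma\ge\ell^{-1-p}$ by lemma \ref{gamma}. Testing \eqref{H} with a cutoff function gives
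\[
(n(r)/r)^{1+p}\le C\sum_{j\ge0}2^{j(\kappa-1-p)}\min\{1,4^j/r^2\}\le Cr^{-2+(\kappa+1-p)_+}\log(2r).
\]
Since $1+p>2$, we may replace $\kappa$ by $\frac12\max\{\kappa,p-1\}$. After finitely many steps $\kappa=(p-1)/2$. For this value the sum is at most $Cr^{-2}$, which gives the second inequality.
\end{proof}

\subsection{Density estimates and blow-down limits}

\begin{lemma}\label{density}
For $1\le L\le r\le R$ and any center,
\begin{gather}
\int_{B_r\cap\{d_S\ge L\}}\en\le CL^{1-p}(r^m+|S\cap B_{4r}|),\label{tail}\\
\int_{B_r}|\xi|\le Cr^{-c}(r^m+|S\cap B_{Cr}|),\label{disc}\\
\Theta(x,r)\le\Theta(x,R)+Cr^{-c}(1+\Theta(x,CR)).\label{almost}
\end{gather}
Moreover $|S\cap B_r(x)|\ge cr^m$ for $x\in S$.
\end{lemma}

\begin{proof}
We first prove the last claim when $|x|\ge16r$. Put $v(r):=r^{-m}|S\cap B_r(x)|$. Apply the Michael--Simon inequality on $\{u=0\}$ to the product of a cutoff for $B_{2r}(x)$ and $\chi(|\nabla u|)$, where $\chi$ passes from $0$ to $1$ in $[g'(0)/4,g'(0)/2]$. By lemma \ref{gamma}, the curvature and the gradient of $\chi(|\nabla u|)$ are at most $C\sqrt\Gamma$ on the support. The points of $S$ where $u$ is not close to a layer have $\Gamma\ge c$. Hence, for large $r$, \eqref{apriori} gives
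\[
v(r)\le Cv(8r)^{\frac m{m-1}}+Cr^{-2}v(8r).
\]
If $v$ were very small at some radius, it would stay so down to a radius of order one. This is impossible.

By covering, $|B_r\cap\{d_S\le\ell\}|\le C\ell|S\cap B_{4r}|+C\ell^n$ for $1\le\ell\le r$. With lemma \ref{decay} this gives \eqref{tail}. Also $|S\cap B_r|\le C\int_{B_{r+2}}\en$.

Next, cover $B_r$ by cubes of side $r^{1/2}$. By \eqref{apriori}, $d_S\ge r^{1/8}$ on half of each cube if $r$ is large. Since $|\xi|\le\en$, Poincar\'e's inequality gives
\[
\int_{B_r}|\xi|\le Cr^{1/2}\int_{B_{2r}}|\nabla\xi|+C\int_{B_{2r}\cap\{d_S\ge r^{1/8}\}}\en .
\]
By \eqref{stress}, \eqref{curl} and $m\ge2$, the first integral on the right is at most $Cr^{-1}(r^m+|S\cap B_{Cr}|)$. This proves \eqref{disc}. Now integrate \eqref{mono} with $\psi=1$. Absorbing the errors, we get first $\sup_{1\le r\le R}\Theta(x,r)\le C(1+\Theta(x,CR))$, and then \eqref{almost}.

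Since $S$ is unbounded, the first paragraph gives $\Theta(0,r)\ge c$ for arbitrarily large $r$. By \eqref{almost} the same holds, with a smaller $c$, for all large $r$. By \eqref{tail}, $|S\cap B_r(0)|\ge cr^m$. Every ball centered on $S$ contains a ball of comparable radius of one of these two kinds.
\end{proof}

\begin{prop}\label{blow}
Let $r_j\to\infty$ and $\sup_j\Theta(x_j,Rr_j)<\infty$ for every $R$. Rescale by $x\mapsto(x-x_j)/r_j$ and divide measures by $r_j^m$. Along a subsequence there is a stationary integral varifold $\V$, with unit normal $\nu$, such that
\[
\en\,dx\rightharpoonup\sigma\|\V\|,\qquad M\,dx\rightharpoonup\sigma\,\nu\otimes\nu\,\|\V\|.
\]
The sets $S$ converge locally in Hausdorff distance to the support of $\V$, and every limit of $|\nabla u|\,dx$ dominates $2\|\V\|$.
\end{prop}

\begin{proof}
By \eqref{apriori} and lemma \ref{gamma}, for each $\delta$ the function $u$ is $\delta$-close to a layer at all points of $S\cap B_{Rr_j}(x_j)$ outside a set of measure $O(r_j^{m-2})$. By the coarea formula there is $\lambda_j\in[g'(0)/4,g'(0)/2]$ such that the hypersurface $\{u=0,\ |\nabla u|>\lambda_j\}$ has boundary of measure $O(r_j^{m-2})$ in this ball. The integral of its curvature is $O(r_j^{m-1})$. Allard's theorem gives an integral limit $\V$. The convergence of the measures follows from the closeness to layers and \eqref{tail}. Stationarity follows from $\dv T=0$, and the Hausdorff convergence from lemma \ref{density}.
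\end{proof}

\section{Reduction to a hypersurface}

\subsection{The case of a single sheet}

We begin with an application of the sliding method \cite{BCN,FV}.

\begin{lemma}\label{slide}
Let $v$ solve \eqref{AC} and take values in the wells outside a closed set $A$. Assume $|z_n-\bar z_n|\le C(1+|z-\bar z|)^{1-c}$ for $z,\bar z\in A$. Assume also that $\pm v(z\pm te_n)>0$ for some $z\in A$ and all large $t$. Then $v$ is a layer with normal $e_n$.
\end{lemma}

\begin{proof}
Fix a unit vector $e$ with $e\cdot e_n>0$. For $t_0$ large and every $z\in A$, the truncated cones $z\pm\{h:2h_n\ge(e\cdot e_n)|h|,\ |h|\ge t_0\}$ miss $A$. Any two upper cones meet, and so do any two lower ones. Thus $v$ lies in the upper well on the former and in the lower well on the latter.

Let $v_t:=v(\cdot+te)$ with $t\ge2t_0$. A segment $[x,x+te]$ either misses $A$ or has an end in one of the cones. So wherever $v_t<v$, both values lie in the same well, and the maximum principle gives $v_t\ge v$.

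Let $t_*$ be the least number such that $v_t\ge v$ for all $t\ge t_*$, and suppose $t_*>0$. If $v_{t_*}-v$ has a positive infimum on $\{\dist(\cdot,A)\le t_*\}$, the same maximum principle lets us decrease $t_*$. Otherwise, by the strong maximum principle, a limit of translates of $v$ by points of $A$ has period $t_*e$. This contradicts the signs on the cones. Hence $\partial_ev\ge0$ for all such $e$, and $v$ is a monotone function of $x_n$.
\end{proof}

For $x\in S$ put $\beta(x,r):=\min_{|e|=1}\sup_{z\in S\cap B_r(x)}|(z-x)\cdot e|/r$. The next result is of Allard type. The use of a weighted monotonicity formula in its proof was suggested by \cite{DGS}.

\begin{prop}\label{allard}
There is $C_1$ such that for every $\delta>0$ there is $\ep>0$ with the following property. Let $x\in S$, $\ell\ge1/\ep$, and $\Theta(x,r)\le1+\ep$ for $\ell\le r\le\ell/\ep$. Let $e$ realize $\beta(x,\ell)$. Then $\beta(x,\ell)\le\delta$, and for $z,\bar z\in S\cap B_{\ell/2}(x)$,
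\begin{equation}\label{flat}
|(z-\bar z)\cdot e|\le C_1\beta(x,\ell)|z-\bar z|+C_1(1+|z-\bar z|)^{\frac{3-p}2}.
\end{equation}
Moreover $u$ is $\delta$-close at $z$ to a layer with normal $\pm e$. The hypothesis holds if $\ell$ is large and $\ell^{1+p}\Gamma(x)$ is small.
\end{prop}

\begin{proof}
The last sentence follows from lemma \ref{gamma} \emph{ii} and proposition \ref{blow}.

Consider a sequence of such balls with $\ep_j\to0$, points $z_j\in S\cap B_{\ell_j}(x_j)$, and radii $r_j\to\infty$ with $r_j\le\ell_j$. By \eqref{almost}, the blow-down at $(z_j,r_j)$ has all its density ratios at the origin at most $1$. So it is a hyperplane of multiplicity one. Thus $\Theta(z_j,r_j)\to1$ and $\beta_j:=\beta(z_j,r_j)\to0$.

We claim that $\beta(z_j,\vartheta r_j)\le\beta_j/2$ for a dimensional $\vartheta$ and large $j$, provided $\beta_j\ge r_j^{(1-p)/2}$. Rescale so that $z_j=0$, the radius is $1$, and $S\cap B_1\subset\{|x_n|\le\beta_j\}$. For $z\in S\cap B_{1/2}$ and a fixed $r<1/4$, integrate \eqref{mono}, centered at $z$, from $\beta_j^2$ to $r$, with $\psi=2\pm x_n/\beta_j$. Note that $\beta_j^2r_j\to\infty$. The function $\psi$ differs from a function with values in $[0,4]$ by at most $Cd_S/\beta_j$. By \eqref{disc} and \eqref{tail}, the negative terms add up to at most $C(\beta_j^2r_j)^{-c}+Cr_j^{1-p}/\beta_j$, which tends to zero. The densities at both radii tend to $1$, so the two choices of sign give
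\[
\frac{z_n}{\beta_j}=\frac1{\sigma|B'_r|}\int_{B_r(z)}\frac{x_n}{\beta_j}\,\en+o(1).
\]
By \eqref{tail}, the measures $x_n\en/\beta_j$ converge along a subsequence to $\sigma h\,dx'$ with $|h|\le1$. The identity shows that $h$ has the mean value property, and that $z_n/\beta_j-h(z')\to0$ uniformly on $S\cap B_{1/4}$. Since $h$ is harmonic, the claim follows.

Therefore, if $\ep$ is small, $\beta(z,\vartheta r)\le\frac12\beta(z,r)+Cr^{(1-p)/2}$ for $1\le r\le\ell/2$. For $r$ large the optimal normals at consecutive scales differ by at most $C\beta(z,r)$, up to sign. Summing over the scales gives \eqref{flat}.

Finally, a limit of $u(z_j+\cdot)$ satisfies the first assumption of lemma \ref{slide}, with $A$ the limit of $S-z_j$. By \eqref{apriori} and lemma \ref{density}, $A$ contains points where this limit is as close to a layer as we wish. The normal of that layer is then almost vertical, so the limit has opposite signs on the upper and lower cones. Hence it is a layer.
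\end{proof}

\subsection{The regularity scale}

Fix $c_1:=\frac{p-1}{2(m+2)}$, a large constant $C_2$, and then a small $\delta_1$. We say that $B$ is a \emph{graph ball} if there is $e$ such that $u$ is $\delta_1$-close to a layer with normal $\pm e$ at every point of $S\cap B$, and $|(z-\bar z)\cdot e|\le\frac1{10}|z-\bar z|+C_2$ on $S\cap B$. In such a ball, away from its boundary, $\{u=0\}$ is a single graph of small slope and $S$ lies within a bounded distance of it. We say that $B$ is \emph{regular} if in addition
\[
|(z-\bar z)\cdot e|\le2C_1(1+|z-\bar z|)^{1-c_1}\qquad\text{on }S\cap B .
\]
Both properties pass to smaller balls. Since $u$ is not a layer, we can take $\delta_1$ so small that no graph ball contains $0$. We take $C_1$ larger than the thickness of the transition set of a layer, so that any given ball around $z\in S$ is regular if $u$ is close enough to a layer at $z$.

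The largest radius of a regular ball centered at $x$ is a $1$-Lipschitz function of $x$. Smoothing it, we get a function $\rho\ge1$, comparable to one plus that radius, with a small Lipschitz constant and $|D^k\rho|\le C_k\rho^{1-k}$. We arrange that $B_{1000\rho(x)}(x)$ is regular whenever $\rho(x)\ge2$. Note that $\rho\le C(1+|x|)$. Set
\[
\Gamma_r(x):=r^{-m}\int_{S\cap B_r(x)}\Gamma,\qquad V:=\rho^{-1-p}+\Gamma_{2\rho}.
\]
By \eqref{apriori}, $V\le C\rho^{-2}$.

\begin{lemma}\label{hardyV}
We have $\int_S(\rho^{-1-p}+\Gamma_{8\rho})\eta^2\le C\cD_S[\eta]$.
\end{lemma}

\begin{proof}
Let $B_{20r}$ be a graph ball centered on $S$, and let $\bar\eta$ be the mean of $\eta$ on $S\cap B_{4r}$. Poincar\'e's inequality on the graph bounds $r^{-2}\int_{S\cap B_{4r}}(\eta-\bar\eta)^2$ by the double integral below. Apply \eqref{H} to $\eta-\bar\eta$ times a cutoff, and use $\Gamma_r\le Cr^{-2}$. We get
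\begin{equation}\label{avg}
\int_{S\cap B_r}\Gamma_r\eta^2\le C\int_{S\cap B_{2r}}\Gamma\eta^2+C\iint_{(S\cap B_{8r})^2}(\eta(x)-\eta(z))^2K_1(x-z).
\end{equation}
Where $\rho$ is bounded we have $\Gamma\ge c$ by lemma \ref{gamma}, and \eqref{H} suffices. Where $\rho$ is large, we sum \eqref{avg} over a Whitney covering to control $\Gamma_{8\rho}$.

Now let $x\in S$ have large $\rho$, and let $\ell\approx\rho(x)$ be the least power of $2$ for which $B_{\ell/2}(x)$ is not regular. By proposition \ref{allard}, either $\Gamma(x)\ge c\ell^{-1-p}$, or $B_{100\ell}(x)$ is a graph ball and $\beta(x,\ell)\ge\ell^{-c_1}$. In the second case the graph is Lipschitz, so its rescaled squared $L^2$ distance to the affine functions is at least $c\ell^{-c_1(m+2)}$. Poincar\'e's inequality and lemma \ref{gamma} \emph{iii} give $\Gamma_{2\ell}(x)\ge c\ell^{-2-(p-1)/2}$. Thus $\rho^{-1-p}\le C\ell^{-(p-1)/2}\Gamma_{2\ell}$ at $x$. We use \eqref{avg} for each $\ell$ and sum the geometric series.
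\end{proof}

\subsection{The hypersurface and its mean curvature}

For a hypersurface $\Sigma$ we denote by $\mu$ its area measure, by $\nu$ its normal, by $A=\nabla_\Sigma\nu$ its second fundamental form and by $\vec H$ its mean curvature vector. We put $\cN(r):=\sup_xr^{-m}\mu(B_r(x))$.

\begin{prop}\label{surface}
There is a smooth properly embedded hypersurface $\Sigma$ of bounded geometry with the following properties.
\begin{itemize}
\item[i.] Each of $S$ and $\Sigma$ lies within distance $C\rho^{1-c}$ of the other. For $x\in\Sigma$, the set $\Sigma\cap B_{c\rho(x)}(x)$ is a single graph, and
\begin{equation}\label{AH}
|A|^2\le CV,\qquad|\vec H|\le C\rho^{-p}+C\rho^{1-c}V .
\end{equation}
\item[ii.] $cr^m\le\mu(B_r(x))\le Cr^m(1+r^{1+p}V(x))$ for $x\in\Sigma$ and $r>0$. For $r\ge1$, $\cN(r)$ is comparable to $\sup_x\Theta(x,r)$.
\item[iii.] For $\eta\in H^1(\Sigma)$,
\begin{equation}\label{HS}
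c\int V\eta^2d\mu\le\int|\nabla\eta|^2d\mu+\iint(\eta(x)-\eta(z))^2K_1(x-z)\,d\mu d\mu+\int\eta^2K_1\,d\mu .
\end{equation}
\item[iv.] If $x_j=0$ in proposition \ref{blow}, then $\Sigma/r_j\to\V$ as varifolds.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: construction.} Let $\varphi^0\ge0$ be a radially decreasing mollifier supported in $B_{1/8}$. Subscripts denote dilations that preserve the integral. Set
\[
\varphi:=2\varphi^0-\varphi^0_2,\qquad\Phi(x):=(\varphi_{\rho(x)}*\sgn u)(x).
\]
Then $\int\varphi(z',0)\,dz'>0$, $\int\varphi(z',0)|z'|^2dz'=0$, and $\varphi*\sgn x_n$ has the sign of $x_n$. Where $\rho\ge L$, with $L$ large, the nodal set is within $C\rho^{1-c}$ of a hyperplane. So there $\{\Phi=0\}$ is a single smooth graph, equally close to that hyperplane.

We modify $\Phi$ near $\{\rho\le L\}$, a set at bounded distance from $S$. First we add bumps, so that $\Phi$ takes values above $1$ and below $-1$ within a bounded distance of each of its points. Next we cover the modified region by unit balls, and split them into finitely many families with disjoint doubles. For each family in turn we add a small constant multiple of a cutoff of each ball. By Sard's theorem and the compactness of bounded sets of $C^\infty$, the constants can be chosen so that $|\Phi|+|\nabla\Phi|\ge c$ on these balls, and so small that the earlier bounds survive (compare \cite{Do}). We set $\Sigma:=\{\Phi=0\}$. Part \emph{i} is clear where $\rho$ is bounded.

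\emph{Step 2: the equation of the nodal graph.} Let $x_0\in\Sigma$ have large $\rho=\rho(x_0)$. Dilate by $1/\rho$, and multiply $\en,M,T$ by $\rho$. Take $e_n$ along the mean normal of the nodal graph $x_n=f(x')$, and choose the origin so that $x_0'=0$ and $f$ has mean zero in $B_1'$. With $\delta^2:=\rho^2V(x_0)$, regularity of the ball and lemma \ref{gamma} give
\begin{equation}\label{f}
\|f\|_{H^2(B_1')}\le C\delta,\qquad\|f\|_\infty\le C\rho^{-c},\qquad\rho^{1-p}\le\delta^2\le C .
\end{equation}
Also $|T|\le C\rho^{1-p}|x_n-f|^{-p}$. Let $\zeta(x_n)$ be a cutoff supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. For $i,j<n$ put $\bar\sigma:=\int\zeta\en\,dx_n$ and $\bar M_{ij}:=\int\zeta M_{ij}\,dx_n$. Then $c\le\bar\sigma\le C$ and $|\bar M|\le C$.

We estimate $\nabla'U$ by lemma \ref{gamma} \emph{iii} for $y\le\rho$ in the original variables, with $z$ the nodal point on the same vertical line, and by $C/y$ for $y\ge\rho$. This gives $|\bar M|\le C(|\nabla f|^2+\rho^2\Gamma(z)+\rho^{1-p})$, so $\|\bar M\|_1\le C\delta^2$. The horizontal components of $\dv T=0$ say that $\nabla\bar\sigma=\dv\bar M+O(\rho^{1-p})$. By Ne\v cas' inequality, the mean $\sigma_0$ of $\bar\sigma$ satisfies $\|\bar\sigma-\sigma_0\|_{3/2}\le C\delta^{4/3}$. Since $\|f\|_3^3\le C\rho^{-c}\delta^2$, we obtain
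\[
\|(\bar\sigma-\sigma_0)f\|_1+\|\bar Mf\|_1\le C\rho^{-c}\delta^2 .
\]
Now multiply the identity $\sum_{i,j<n}\partial_i\partial_jT_{ij}=\partial_n^2T_{nn}$ by $\zeta x_n$ and integrate in $x_n$. We find
\begin{equation}\label{lap}
\sigma_0\Delta f=\rho^{1-p}(q_0-\partial_i\partial_jq_{ij})+\partial_i\partial_j\mathcal R_{ij},\qquad\|\mathcal R\|_1\le C\rho^{-c}\delta^2,
\end{equation}
with the bounded functions
\[
q_0:=\rho^{p-1}\int(\zeta x_n)''T_{nn}\,dx_n,\qquad q_{ij}:=\rho^{p-1}\int\zeta\,(x_n-f)T_{ij}\,dx_n .
\]

\emph{Step 3: the curvature of $\Sigma$.} With $r=\rho(x)/\rho(x_0)$ we have
\[
\pm\Phi(x)=2\int dz'\int_0^{x_n-f(z')}\varphi_r(x'-z',h)\,dh .
\]
The integrand is even in $h$. Let $\psi$ be $\varphi(\cdot,0)$ normalized to have integral $1$. By the implicit function theorem, $\Sigma$ is near $x_0$ the graph of a function $f^*$ with $\|f^*\|_{C^2}\le C\|f\|_1$, and $f^*-\psi_r*f=O(\|f\|_3^3)$ in $C^2$. Here $r$ is evaluated on the graph. Since $\psi$ is radial with zero second moment, $\partial_r\psi_r$ is the Laplacian of a compactly supported function of integral zero. Hence
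\begin{equation}\label{hess}
D^2f^*(0)=\int\psi\,D^2f+\int\Psi\,\Delta f+O(\rho^{-c}\delta^2),
\end{equation}
where the matrix $\Psi$ is bounded in $C_c^2(B'_{1/2})$ and $\int\Psi=0$. Now \eqref{f} and \eqref{lap} give \eqref{AH}.

\emph{Step 4: the remaining claims.} At the scale $\rho$ the sets $S$ and $\Sigma$ have comparable measures. So \emph{ii} follows from \emph{i} and lemmas \ref{gamma} and \ref{density}.

For \emph{iii}, let $\hat\eta(x)$, $x\in S$, be a smooth average of $\eta$ over $\Sigma\cap B_{\rho(x)+C}(x)$. If $\rho(x)$ is large and $|x-z|\le\rho(x)$, Poincar\'e's inequality bounds $(\hat\eta(x)-\hat\eta(z))^2$ by $C|x-z|^2$ times the mean of $|\nabla\eta|^2$ over $\Sigma\cap B_{8\rho}(x)$, and $\int_S|x-z|^2K_1(x-z)\,dz\le C$. For the other pairs we use Jensen's inequality, since the averaging decreases $K_1$ by at most a constant factor. Thus $\cD_S[\hat\eta]$ is controlled by the right hand side of \eqref{HS}. So is the error made by replacing $\eta$ with its averages on the left, because $V\le C\rho^{-2}$. We conclude by lemma \ref{hardyV}.

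For \emph{iv}, the region $\{\rho\le L\}$ has measure $O(r_j^{m-2})$ for each $L$. Elsewhere $f$ and $f^*$ are both $O(\rho^{-c})$ in $L^\infty\cap H^1$, by interpolation in \eqref{f}.
\end{proof}

The same computation identifies the force between sheets.

\begin{lemma}\label{force}
Let $x_j\in\Sigma$, $\rho_j:=\rho(x_j)\to\infty$ and $\rho_j^{1+p}V(x_j)\le C$. Suppose that $u(x_j+\rho_j\,\cdot)$ converges a.e.\ to a function $u_\infty(x_n)$ with values $\pm1$ and jumps at $a_1<\dots<a_l$, where $a_k=0$. Then
\[
\sigma\rho_j^p\,\vec H(x_j)\cdot e_n\to\frac{4c_s}p\sum_{i\ne k}(-1)^{i-k}\sgn(a_i)|a_i|^{-p}.
\]
\end{lemma}

\begin{proof}
We keep the notation of step 2. Both $\Gamma$ and $\nabla f$ tend to zero in measure, so $\sigma_0\to\sigma$. Away from the sheet, $\rho^{p-1}T$ converges to the stress of the extension of $u_\infty$, without the potential term. This limit depends only on $x_n$, and its $nn$ component has constant values $T^\pm$ on the two sides of $0$. By dominated convergence the $q_{ij}$ tend to constants and $q_0\to T^--T^+$. By \eqref{lap} and \eqref{hess}, the limit we seek is $T^--T^+$.

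For a function $v(x_n)$, the $nn$ component is a quadratic form $B(v,v)$ with $\partial_nB(v,v)=v'(-\Delta)^sv$. Write $u_\infty=\pm\sgn x_n+\tilde u$, where $\tilde u=0$ near $0$. The diagonal terms do not jump at $0$, the first one by symmetry. Polarizing, we get $T^+-T^-=\pm2(-\Delta)^s\tilde u(0)$, and this gives the formula.
\end{proof}

\section{Some new entropy inequalities}

\subsection{Gaussian smoothing}

Let $\pi=\omega\mu$ be a probability measure on $\Sigma$. We assume that $\omega$ is smooth and comparable to $K_1$, with $|\nabla\omega|+|\nabla^2\omega|$ bounded by a multiple of $\omega$. These bounds serve only to justify the integrations by parts. Put
\[
\Pi:=\nu\otimes\nu,\qquad P:=I-\Pi,\qquad v:=\nabla_\Sigma\log\omega,\qquad b:=|A|+|v|.
\]
Let $X$ have law $\pi$, let $Z$ be an independent centered Gaussian vector with covariance $I/t$, and set $Y:=X-tZ$. The density of $Y$ is $\theta:=G_t*\pi$, where $G_t$ is the Gaussian with covariance $tI$. Functions on $\Sigma$ are evaluated at $X$, and a bar denotes conditional expectation given $Y$. Let $(X',Z')$ be a copy of $(X,Z)$, conditionally independent given $Y$, and $\varkappa:=1+t|Z|^2+t|Z'|^2$. Define
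\[
\cE(t):=\E|\Pi-\bar\Pi|^2,\qquad\cG(t):=\E\big[|v|^2-v\cdot\nabla\log\theta(Y)\big],\qquad\cH(t):=\E\frac{|\vec H|\varkappa}{\rho+\sqrt t}.
\]
If $\pi$ moves by the heat flow of $\Sigma$, then $\cG$ is the entropy production of $\pi$ minus that of $\theta$.

\begin{prop}\label{entropy}
With $\psi(x):=\min\{x,x^3\}$ and $C$ independent of $\omega$,
\begin{align}
\cG&\ge\tfrac34\big(\cE'-\tfrac3{4t}\cE\big)-C\,\E b^2-C\cH,\label{E1}\\
\cG&\ge\tfrac34\big(\cE'-\tfrac1t\cE\big)-\tfrac Ct\,\E\psi(\sqrt t\,b)-C\cH.\label{E2}
\end{align}
\end{prop}

The point of \eqref{E2} is that its error can be summed over all scales, since $\int_0^\infty t^{-2}\psi(\sqrt t\,b)\,dt=Cb^2$.

\begin{proof}
\emph{Step 1: basic identities.} By dilation we take $t=1$. For a function $f$ of $X$ we have $\nabla(\theta\bar f)=\theta\,\overline{fZ}$. Put $w:=v+\vec H$. For a function $f$ of $(X,Y)$, integration by parts on $\Sigma$ gives
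\begin{equation}\label{ibp}
\overline{f\,PZ}=\overline{\nabla_\Sigma f+fw}.
\end{equation}
Let $\nn:=\overline{\Pi Z}$. From these two rules,
\begin{gather*}
\nabla\log\theta=\bar Z=\nn+\bar w,\qquad\dv(\theta\bar\Pi)=\theta\nn,\qquad\dv\bar\Pi=\bar P\nn-\bar\Pi\bar w,\\
\Delta\theta=\theta\big(\overline{(\nu\cdot Z)^2}-1+\overline{w\cdot Z}\big),\qquad\partial_k(\theta\bar\Pi_{ij})-\partial_j(\theta\bar\Pi_{ik})=\theta\bar C_{ijk},
\end{gather*}
where $C_{ijk}:=A_{ik}\nu_j-A_{ij}\nu_k+\nu_i(\nu_jv_k-\nu_kv_j)$.

Set $\varepsilon:=1-|\bar\Pi|^2$ and $D:=\bar\Pi-\Pi$, so that $\varepsilon=\overline{|D|^2}$ and $\cE=\int\theta\varepsilon$. Both $\theta$ and $\theta\bar\Pi$ solve $\partial_t=\frac12\Delta$. This gives $\cE'=\E|\nabla\bar\Pi|^2$, and also $\partial_t(\theta\varepsilon)=\bar P:\Delta(\theta\bar\Pi)-\frac12\varepsilon\Delta\theta$. Writing $\Delta(\theta\bar\Pi_{ij})=\partial_j(\theta\nn_i)+\partial_k(\theta\bar C_{ijk})$ and integrating by parts, we get
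\begin{equation}\label{Eprime}
\cE'=\E\Big[\nn\cdot\dv\bar\Pi+C_{ijk}\partial_k\bar\Pi_{ij}-\tfrac12\varepsilon\big((\nu\cdot Z)^2-1+w\cdot Z\big)\Big].
\end{equation}
Elementary algebra shows that
\begin{gather*}
\nn\cdot\dv\bar\Pi=\nn\cdot\bar P\nn-\nn\cdot\bar w+\bar w\cdot\dv\bar\Pi+\bar w\cdot\bar\Pi\bar w,\\
\cG=\E\big[|v-\bar w|^2-\nn\cdot\bar w+\vec H\cdot(\bar Z-2\bar w)\big].
\end{gather*}

\emph{Step 2: the terms with a sign.} Since $v\perp\nu$, we have $\bar w\cdot\bar\Pi\bar w\le\overline{|v-\bar w|^2}$. By Cauchy--Schwarz, $\nn\otimes\nn\le\overline{(\nu\cdot Z)^2}\,\bar\Pi$. The eigenvalues $\lambda_i\ge0$ of $\bar\Pi$ add up to $1$, so $\lambda_i(1-\lambda_i)\le\sum_{j<k}\lambda_j\lambda_k=\varepsilon/2$. Therefore
\[
\nn\cdot\bar P\nn\le\tfrac12\varepsilon\,\overline{(\nu\cdot Z)^2}.
\]

By proposition \ref{surface} \emph{i} and $|A|\le C/\rho$, both $|\Pi-\Pi'|$ and $|\nu\cdot(X-X')|/|X-X'|$ are at most $C\min\{1,|X-X'|/\rho\}$. Now $\E[\vec H\cdot\bar Z]=\E[\vec H\cdot(X'-X)]$ and $\E[\vec H\cdot\bar w]=\E[\vec H\cdot(\Pi-\Pi')Z']$. These two terms are thus $O(\cH)$, and so is $\E[\vec H\cdot\dv\bar\Pi]=-\E[\vec H\cdot DZ]$. Combining all this with \eqref{Eprime},
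\begin{equation}\label{mid}
\cG\ge\cE'-\tfrac12\cE-\E\big[v\cdot\dv\bar\Pi+C_{ijk}\partial_k\bar\Pi_{ij}\big]-C\,\E[b|Z|\varepsilon]-C\cH .
\end{equation}

\emph{Step 3: the linear terms.} Gaussian integration by parts at fixed $X$ lets us replace $\partial_k\bar\Pi$ by $-Z_kD$. The terms of the bracket that contain $v$ become $-v\cdot DPZ-(\nu\cdot D\nu)(v\cdot Z)$, since the mixed components of $D$ cancel. The term with $A_{ij}\nu_k$ becomes $(A:D)(\nu\cdot Z)$. The matrix $PDP$ is nonnegative, and its trace equals $-\nu\cdot D\nu=\frac12(|D|^2+\varepsilon)$. So these terms are at most $Cb|Z|(|D|^2+\varepsilon)$.

The remaining term is $\frac12B\cdot\nabla\bar\Pi$, where $B:=\nabla_\Sigma\Pi$. Put $\gamma:=\overline{B1_{\{b\le1\}}}$, which is bounded. The expectation of this term is at most $\frac14\cE'+\frac14\E|\gamma|^2+C\,\E[b1_{\{b>1\}}]$. Hence
\begin{equation}\label{mid2}
\cG\ge\tfrac34\cE'-\tfrac12\cE-\tfrac14\E|\gamma|^2-C\,\E\big[b|Z|(|D|^2+\varepsilon)\big]-C\,\E\psi(b)-C\cH .
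\end{equation}
The fourth term is at most $C\|b\|_2\sqrt\cE\le\frac1{16}\cE+C\,\E b^2$ in absolute value. This proves \eqref{E1}.

\emph{Step 4: the cancellation of the curvature.} Let $\mathsf R_{ij}:=D_{ij}+\gamma_{ijk}(PZ)_k$. By \eqref{ibp},
\begin{gather*}
\overline{D\otimes PZ}=-\bar B+\overline{D\otimes w},\qquad\overline{PZ\otimes PZ}=\bar P+O\big(\overline{b|Z|}\big),\\
\overline{|PZ|^4}\le C+C\,\overline{b(1+|Z|)^3}.
\end{gather*}
Expanding $|\mathsf R|^2$ with the first two identities, we find
\[
\E|\gamma|^2+\E|\mathsf R|^2\le\cE+C\,\E\big[b(1+|Z|)(|\gamma|^2+|D|^2)\big]+C\,\E\psi(b).
\]
Consider the cubic terms here and in \eqref{mid2}. The event $\{b>1\}$ contributes at most $C\,\E\psi(b)$, because $\gamma,D,\varepsilon$ are bounded and $Z$ is independent of $X$. By Jensen, $\E|\gamma|^3\le C\,\E\psi(b)$ and $\E\varepsilon^{3/2}\le\E|D|^3$. So, by Young's inequality, the event $\{b\le1\}$ contributes at most $\delta\,\E|D|^3+C_\delta\,\E\psi(b)$ for any $\delta>0$. Finally $|D|^3\le C|\mathsf R|^2+C|\gamma|^3|PZ|^3$, and the fourth moment bound gives $\E[|\gamma|^3|PZ|^3]\le C\,\E\psi(b)$. For $\delta$ small all the cubic terms are absorbed by $\E|\mathsf R|^2$, and \eqref{mid2} becomes \eqref{E2}.
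\end{proof}

\subsection{Proof of theorem \ref{energy}}

It suffices to show that $\cN$ is bounded. Indeed, then $\int_{B_R}(\en+|\nabla u|)\le CR^m$ for all balls, by proposition \ref{surface} and \eqref{res}. The bound on $F$ follows from $\int_{B_R}|u(\cdot+z)-u|^2\le CR^m\min\{|z|,|z|^2\}$.

Suppose that $\cN$ is unbounded. By \eqref{almost}, $\cN(r)\le C\cN(R)$ for $r\le R$, so $\cN\to\infty$. By \eqref{apriori}, $\cN(r)\le Cr^{(p-1)/2}$ for $r\ge1$. Hence there are arbitrarily large $r_0$ with
\begin{equation}\label{r0}
\cN(r_0^{3/2})\le N^{8/5},\qquad N:=\cN(r_0).
\end{equation}
We will prove $N\le C$. No constant below depends on $r_0$.

\emph{Step 1: the flow.} Let $k(x,z)$ be $K_1(x-z)$ times a smooth symmetric cutoff, which vanishes for $|x-z|\le c(\rho(x)+\rho(z))$ and equals $1$ beyond twice that distance. On $\Sigma$ define
\[
\cL f(x):=\Delta_\Sigma f(x)+\int(f(z)-f(x))k(x,z)\,d\mu(z).
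\]
Choose $x_0$ with $\mu(B_{r_0}(x_0))\ge Nr_0^m/2$. We solve $\partial_\tau\omega=\cL\omega$ for $r_0^2\le\tau\le r_0^3$. The initial probability density is proportional to a cutoff of $B_{r_0}(x_0)$ plus a very small multiple of $(1+|x|^2)^{-(n+p)/2}$. The comparison principle and Schauder estimates show that $\omega$ keeps the properties required above. The entropy $\Ent\pi:=-\int\omega\log\omega\,d\mu$ has derivative
\[
I:=\E|v|^2+\frac12\iint(\omega(x)-\omega(z))\log\frac{\omega(x)}{\omega(z)}\,k\,d\mu d\mu .
\]
The pairs removed by the cutoff lie on a single graph, so their $K_1$-energy is controlled by the Dirichlet integral. Thus $I$ controls the first two terms on the right of \eqref{HS} for $\eta=\sqrt\omega$, and
\begin{equation}\label{EV}
\E V+\E b^2\le C(I+\E K_1)\le C\hat I,\qquad\hat I:=I+\E K_1+1/\tau .
\end{equation}

For dyadic $\ell$ put $J_\ell(x):=\ell^{-n-p}\mu(B_\ell(x))$ if $\ell\ge c\rho(x)$, and $J_\ell(x):=0$ otherwise. Jumps of length in $(\ell/2,\ell]$ occur at a rate at most $CJ_\ell$, and $J_\ell\le C\min\{V,\ell^{-(3+p)/2}\}$. With \eqref{AH} and $\rho\le CV^{-1/2}$, this gives, for some small $\kappa>0$,
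\begin{equation}\label{drift}
\mathfrak d:=|\vec H|+\sum_\ell\ell J_\ell\le CV^{\frac12+\kappa}.
\end{equation}

\emph{Step 2: we claim that}
\begin{equation}\label{budget}
\int_{r_0^2}^{r_0^3}\hat I\,d\tau\le C\log r_0 .
\end{equation}
Since $\mathfrak d$ is bounded, $\E|X-x_0|\le C\tau$. So $\Ent\pi\le C\log r_0$, which bounds $\int I$. The term $\E K_1$ comes from the unstable directions. To bound it let $\upsilon(h):=\log(1+h)+(1+h)^{-\kappa/2}$ and $\Upsilon(x):=\upsilon(|x|^2/L^2)$. We have $\upsilon''\le0$ and $(h\upsilon')'\ge c(1+h)^{-1-\kappa/2}$. Write $\langle x\rangle:=L+|x|$. Since $m\ge2$, for $L$ large \eqref{drift} and Young's inequality give
\[
\cL\Upsilon\ge cL^{\kappa}\langle x\rangle^{-2-\kappa}-C\mathfrak d\,\frac{\log\langle x\rangle}{\langle x\rangle}\ge cL^{-2}1_{B_L}-CL^{-\kappa}V .
\]
Comparing $\sqrt\omega$ with its values on $B_L$ gives $\mu(B_L)\,\E K_1\le C\pi(B_L)+C_LI$, and $\mu(B_L)\ge cL^2$. For a fixed large $L$, \eqref{EV} then yields $\frac d{d\tau}\E\Upsilon\ge c\,\E K_1-CI$. As $|\E\Upsilon-\Upsilon(x_0)|\le C\log r_0$, the claim follows.

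By \eqref{drift}, \eqref{budget} and H\"older's inequality,
\begin{equation}\label{drift2}
\int_{r_0^2}^\tau\E\mathfrak d\le C\tau^{\frac12-\kappa}\log r_0 .
\end{equation}
Differentiating $\E\sqrt{\tau+|X-x_0|^2}$, we conclude that $\E|X-x_0|\le C\sqrt\tau$.

\emph{Step 3: the multiplicity at scale $r$.} With $t=r^2$ put
\begin{equation}\label{fr}
f_r:=\log r+G_t*\log\theta-\log\omega,\qquad\cS_r:=\E f_r=\Ent\pi+\int\theta\log\theta+\log r .
\end{equation}
Up to a constant, $\cS_r$ plays the role of the logarithm of the number of sheets that $\pi$ occupies in a ball of radius $r$. Note that $\cS_r-\log r$ is nonincreasing in $r$. By Jensen's inequality,
\begin{equation}\label{expf}
\E e^{f_r}\le\E[r\,G_{2t}*\mu]\le C\min\{\cN(r),\,1+r^{1+p}\E V\}.
\end{equation}
We use the second bound up to $r=\tau^{1/(1+p)}$, and the monotonicity beyond it. Since $1+p>2$,
\begin{equation}\label{upper}
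\cS_r\le\tfrac9{10}\log N+C\tau\hat I\qquad\text{for }r^{1+p}\le N^{9/5}\tau .
\end{equation}

We also have the lower bound
\begin{equation}\label{lower}
\cS_{\sqrt\tau}\ge\log N-C\qquad\text{at time }\tau .
\end{equation}
To prove it at a time $\tau_1$, let $h:=\tau^{-m/2}e^{-|x-x_0|^2/4\tau}+\tau_1^{-m/2}$. Then $\partial_\tau h\ge P:D^2h$, and $\log h$ has Lipschitz constant $\lambda\le C(\tau^{-1}\log r_0)^{1/2}$. Hence
\[
\frac d{d\tau}\E\log\frac h\omega\ge\E|v-\nabla_\Sigma\log h|^2-C\lambda\,\E\mathfrak d .
\]
By \eqref{drift2} the last term has bounded integral. Initially $\E\log(h/\omega)\ge\log N-C$, and at time $\tau_1$ we have $h\le2\tau_1^{-m/2}$. So $\Ent\pi\ge\log N+\frac m2\log\tau_1-C$. The first moment bound gives $-\int\theta\log\theta\le\frac n2\log\tau_1+C$ for $t=\tau_1$, as in \cite{Na}. This proves \eqref{lower}.

\emph{Step 4: almost monotonicity.} Let $\ep:=(2-p)/3$, $r_1:=r_0^{1+\ep}$ and
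\[
r_-:=\max\{r_0,(N^{9/5}\tau)^{\frac1{1+p}}\},\qquad r_+:=\min\{\sqrt\tau,r_1\},\qquad\phi:=\min\{1,(r/r_-)^{1/2}\}.
\]
We stop the flow when $r_-$ reaches $r_1$, which happens before $\tau=r_0^3$. Since $N\le Cr_0^{(p-1)/2}$, we have $r_-\le r_+$ until then. We claim that
\begin{equation}\label{almostS}
\int_0^{r_+}\phi\,\partial_\tau\cS_r\,\frac{dr}r\ge-C\hat I .
\end{equation}

We have $\partial_\tau\cS_r=\cG(r^2)+\iint(f_r(z)-f_r(x))k\,d\mu(z)d\pi(x)$. Apply \eqref{E1} for $r\le r_-$ and \eqref{E2} for $r\ge r_-$. In both ranges the main term, multiplied by $\phi/t$, is $\frac34(\phi\cE/t)'$. Its integral is nonnegative, because $\cE\le C\,\E|X-X'|^2\le Ct$ and $\phi$ vanishes at $0$. The terms with $b$ contribute at most $C\,\E b^2$.

It remains to estimate $\cH$ and the jumps. We use the elementary inequality
\begin{equation}\label{dec}
\E[J\zeta]\le\iota\log\frac{e\,\Lambda\,\E e^\zeta}\iota\qquad\text{if }\zeta\ge0,\ \ 0\le J\le\Lambda,\ \ \E J\le\iota\le\Lambda .
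\end{equation}
It gives $\E[V\varkappa]\le C\hat I\log r_0$. So the part $\rho^{1-c}V$ of \eqref{AH} contributes to $\cH$ at most $C\min\{1,r^{-c}\}\hat I\log r_0$. The integral of this against $\phi\,dr/r$ is $O(r_0^{-c}\hat I)$. The part $\rho^{-p}$ contributes at most $C\sum_\ell\min\{1,\ell/r\}\E[J_\ell\varkappa]$.

Consider the jumps of length about $\ell\le r$. The term $-\log\omega$ of $f_r$ makes a nonnegative contribution. The function $G_t*\log\theta$ has Hessian at least $-I/t$, and its gradient at $X$ is $\E[Z'|X]$. So these jumps contribute at least $-C(\ell/r)\E[J_\ell\varkappa]$.

Now let $\ell>r$. We have $e^{-f_r(z)}\le Cr^m\omega(z)/\pi(B_r(z))$, so $\int_{B_\ell}e^{-f_r}d\mu\le C\ell^n/r$. Therefore $\int_{B_\ell(x)}f_r^-\,d\mu\le C\mu(B_\ell(x))\log(2\ell/r)$ for $x\in\Sigma$. Altogether, the remaining errors at scale $r$ are bounded by
\begin{equation}\label{errors}
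C\sum_\ell\min\{1,\ell/r\}\,\E\big[J_\ell\big(\varkappa+f_r^++\log_+(\ell/r)\big)\big].
\end{equation}

Let $r_*:=(N^{8/5}\tau)^{1/(1+p)}$. By \eqref{r0}, $J_\ell\le C\tau^{-1}(r_*/\ell)^{1+p}$ for $\ell\le r_0^{3/2}$. For larger $\ell$ we have $\ell^2\ge\tau$, so $J_\ell\le C\tau^{-1}\ell^{-c}$. Also $\E J_\ell\le C\hat I$, and $\E e^{c(\varkappa+f_r^+)}\le CN^2$ by \eqref{expf}. Thus \eqref{dec} bounds $\E[J_\ell(\varkappa+f_r^+)]$ by $C\hat I\log N\log(2r_*/\ell)$ for $\ell\le r_*$, and by $C\hat I(r_*/\ell)^c\log N$ for $\ell\ge r_*$. The integral of \eqref{errors} against $\phi\,dr/r$ is then at most $C\hat I(r_*/r_-)^c\log N$. Since $r_*/r_-\le N^{-c}$, this proves \eqref{almostS}.

\emph{Step 5: conclusion.} Let $\mathcal F:=\int_0^{r_+}\phi\,\cS_r\,dr/r$. By \eqref{upper}, \eqref{lower} and \eqref{almostS},
\[
\frac{d\mathcal F}{d\tau}\ge\log N\,\frac{d\log r_+}{d\tau}-\frac9{10}\log N\,\frac{d\log r_-}{d\tau}-C\hat I .
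\]
Both $r_+$ and $r_-$ go from $r_0$ to $r_1$. At the start $\mathcal F\ge-C$, by \eqref{lower} and the monotonicity of $\cS_r-\log r$. At the end $\mathcal F\le C\log r_0$, by \eqref{expf}. Integrating and using \eqref{budget}, we get $\frac\ep{10}\log N\log r_0\le C\log r_0$. So $N\le C$, a contradiction. \qed

\section{Preliminary results}

We now assume $n\le7$. Since the density is bounded, \eqref{HS} gives
\begin{equation}\label{Vr}
\int_{B_r(x)}V\,d\mu\le Cr^{m-2}\qquad\text{for }r\ge1.
\end{equation}

\subsection{Reduction to the flat case}

\begin{prop}\label{cone}
There is an integer $N\ge2$ such that every limit of $\Sigma/R_j$, with $R_j\to\infty$, is a hyperplane of multiplicity $N$.
\end{prop}

\begin{proof}
By \eqref{almost}, $\Theta(0,R)$ has a positive limit $N$, so each blow-down $\V$ is a cone of density $N$. The left hand side of \eqref{curl} is lower semicontinuous under weak convergence of measures. On the regular part of $\V$, the curl of $\nu\otimes\nu\,\|\V\|$ is $(A_{ik}\nu_j-A_{ij}\nu_k)\|\V\|$. So this part is stable away from the origin, as in \cite{To}.

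Suppose that a tangent cone of $\V$ is supported on three or more half-hyperplanes with a common boundary. It is a limit of $(\Sigma-x_j)/r_j$ with $r_j\to\infty$. Apply proposition \ref{entropy} with $\omega$ proportional to $(\Lambda^2r_j^2+|x-x_j|^2)^{-(n+p)/2}$, where $\Lambda$ is large. For $t=r^2\le r_j^2$, the two-sided density bounds give $|f_r|\le C$ and $\E[\varkappa|X]\le C$, with $f_r$ as in \eqref{fr}. Also $|\vec H|\le C\rho V$. By \eqref{Vr}, the three quantities $\E b^2$, $\cH$ and $\cG=\int f_r\Delta_\Sigma\omega\,d\mu$ are at most $C(\Lambda r_j)^{-2}$. Integrating \eqref{E1} from $t=0$ gives $\cE(r_j^2)\le C\Lambda^{-2}$. But on the limit cone $\varepsilon\ge c$ within unit distance of the common boundary, so $\liminf\cE(r_j^2)\ge c/\Lambda$. This is a contradiction.

By theorem \ref{wick}, $\V$ is smooth outside the origin. By Simons' theorem \cite{Sim}, a stable minimal cone in $\R^n$, $3\le n\le7$, that is smooth outside the origin is a hyperplane. If $N=1$, proposition \ref{allard} with $x=0$ and $\ell\to\infty$ shows that $u$ is a layer, which we have excluded.
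\end{proof}

For the rest of the section $R=R_j\to\infty$, the limit of $\Sigma/R$ is supported on $\{x_n=0\}$, and $\Omega\Subset\R^m\setminus\{0\}$ is a fixed annulus. We consider only the part of $\Sigma$ in $R\,(\Omega\times(-1,1))$. It lies in $\{|x_n|\le o(R)\}$.

\subsection{Decomposition into graphs}

The next lemma uses the horizontal stability inequality and the two-dimensional classification in the manner of \cite{To,L2}.

\begin{lemma}\label{schoen}
For each $\vartheta>0$ we have $\int_{\{|\nu'|\ge\vartheta\}}|A|^2d\mu=o(R^{m-2})$.
\end{lemma}

\begin{proof}
By \eqref{res} and the proof of proposition \ref{blow}, $\int_{B_{CR}}|\nabla'u|=o(R^m)$. So the horizontal version of \eqref{SZ} gives $\int\Gamma'=o(R^{m-2})$ on any region $\{cR\le|x|\le CR\}$.

If $\Gamma'$ vanishes identically for a limit of translates at infinity, that limit depends on two variables, and theorem \ref{2D} applies. By compactness, each point of $S$ in our region with $\rho\le L$ is the center of a ball of radius $C_L$ on which $\int\Gamma'\ge c_L$. Hence $\{\rho\le L\}$ contributes $o(R^{m-2})$ for every $L$.

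Let $x_0\in\Sigma$ have large $\rho$ and $|\nu'|\ge\vartheta$. At a nodal point with $|\nu'|\ge\vartheta/4$, the proof of lemma \ref{gamma} \emph{iii}, applied to $\nabla'u$, gives $|\partial_\tv\nu|^2\le C_\vartheta\Gamma'$ for horizontal tangent unit vectors $\tv$. Use the local coordinates of \eqref{f}, and let $\tv$ be a unit vector orthogonal to both the local and the global vertical axes. Then
\[
|D^2f\,\tv|\le C_\vartheta\big(\rho\sqrt{\Gamma'}+|\nabla f||D^2f|\big),\qquad\|\nabla f\|_2\le C\rho^{-c}.
\]
These vectors span $m-1$ dimensions. By \eqref{hess} and \eqref{lap} we control $D^2f^*\tv$ and the trace of $D^2f^*$, and therefore the whole matrix:
\[
|A(x_0)|^2\le C_\vartheta\,\rho^{-m}\int_{S\cap B_{2\rho}(x_0)}\Gamma'+C_\vartheta\,\rho^{-c}V(x_0).
\]
Integrate over $\{\rho\ge L\}$, use \eqref{Vr}, and let $L\to\infty$.
\end{proof}

\begin{lemma}\label{graphs}
There are locally Lipschitz functions $\zeta=\zeta_j:\Omega\to[0,1]$, with $\zeta\to1$ in $H^1$ and $|\{\zeta<1\}|\to0$, and smooth functions $f_1<\dots<f_N$ on $\{\zeta>0\}$, such that
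\[
X_k(x'):=(Rx',f_k(x'))\in\Sigma,\qquad\sup|\nabla f_k|=o(R).
\]
Outside a subset of $\Omega$ of measure $o(1)$ the points are \emph{typical}, in the following sense. For typical points $x'_j$ and any $\ell_j=o(R)$, the area measure of $(\Sigma-X_k)/\ell_j$ has the same weak limits as that of the $N$ horizontal hyperplanes at heights $(f_i-f_k)/\ell_j$.
\end{lemma}

\begin{proof}
By lemma \ref{schoen}, there are $\vartheta_j\to0$ such that $\vartheta_j^{-2}\int_{\{|\nu'|\ge\vartheta_j\}}(1+|A|^2)\to0$ on $\Sigma/R$. Let $\chi(\nu)$ be a cutoff equal to $1$ for $|\nu'|\le\vartheta_j$ and to $0$ for $|\nu'|\ge2\vartheta_j$. Let $\chi_k(x')$ be the $k$-th largest value of $\chi$ on the points of $\Sigma/R$ above $x'$, or $0$ if there are fewer than $k$ points. These functions are locally Lipschitz, with $\|\nabla\chi_k\|_2\to0$ and $\|\nabla\sum_k\chi_k\|_1\to0$. Outside a set of measure $o(1)$ they take only the values $0$ and $1$. Their sum converges to $N$ weakly, and hence in $L^1$. So $\zeta:=\chi_N-\chi_{N+1}$ has the stated properties. Where $\zeta>0$, the $N$ least tilted points form the graphs.

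The functions $|\nabla(\zeta f_k/R)|$ and $1_{\{\zeta<1\}}$ tend to zero in $L^1$. So does the mass of the projection of the area of $\Sigma/R$ not covered by the graphs over $\{\zeta=1\}$. Call $x'$ typical if it is not too close to $\partial\Omega$ and the maximal functions of these three quantities are at most a suitable $o(1)$ at $x'$. At such a point, Poincar\'e's inequality shows that the mean of $|\zeta f_k-f_k(x')|$ over $B'_{\ell/R}(x')$ is $o(\ell)$. The last claim follows.
\end{proof}

\subsection{The interaction between the sheets}

Let $H_k$ be the mean curvature of $\Sigma$ at $X_k$, with respect to the upward normal. Put
\[
d_k:=f_{k+1}-f_k,\qquad D:=\sum_k(2k-N-1)f_k=\sum_kk(N-k)d_k .
\]
By proposition \ref{surface}, $\rho(X_k)+\rho(X_{k+1})\le Cd_k$.

\begin{prop}\label{inter}
There are functions $\mathcal W_j\ge0$ on $\Omega$ such that
\begin{equation}\label{Whardy}
\int\mathcal W_j\eta^2\le\int|\nabla\eta|^2+o(1)\qquad\text{for each }\eta\in C_c^\infty(\Omega).
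\end{equation}
Moreover, if $w_j\ge cR^\alpha$ and $L$ is fixed, then on $\{\zeta>0,\ D\le Lw_j\}$,
\begin{equation}\label{Weq}
\frac{R^2}{w_j}\sum_k(2k-N-1)H_k\le\frac1p\,\frac D{w_j}\,\mathcal W_j+o(1),
\end{equation}
where the error tends to zero in $L^1$.
\end{prop}

\begin{proof}
Let $\ell:=R^\alpha$, so that $\ell^{1+p}=R^2$. Define
\[
F_k:=\frac{4c_s}{p\sigma}\sum_{i\ne k}(-1)^{i-k}\sgn(i-k)|f_i-f_k|^{-p}.
\]
By \eqref{Vr}, $R^2V(X_k)$ is bounded in $L^1$. Take a sequence of typical points at which these $N$ numbers stay bounded. Then $\rho(X_k)\ge c\ell$ for all $k$. If $\rho(X_k)/\ell\to\infty$, then $F_k$ and $\rho(X_k)^{-p}$ are $o(\ell^{-p})$. If $\rho(X_k)/\ell$ stays bounded, then along a subsequence $(S-X_k)/\ell$ converges to distinct horizontal hyperplanes. Each is the limit of a single nodal graph, across which $u$ changes sign. Lemma \ref{force} gives $H_k-F_k=o(\ell^{-p})$.

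Consequently $\ell^p\big(|H_k-F_k|-C\rho^{1-c}V\big)_+\to0$ in measure. This function and $\ell^p|F_k|$ are at most $C(\ell/\rho)^p\le C(R^2V)^{p/(1+p)}$, so both are equi-integrable. On $\{D\le Lw_j\}$ we have $R^2\rho^{1-c}V/w_j\le C_Lw_j^{-c}R^2V$, which tends to zero in $L^1$. Since $R^2/w_j\le C\ell^p$, we may replace $H_k$ by $F_k$ in \eqref{Weq}, and discard any set of measure $o(1)$.

Next, the integrand that defines $\Gamma_0(x)$ is at least $2\big(\partial_nu(x)\partial_nu(z)\big)^-K(x-z)$. Consecutive sheets have opposite orientations, and $u$ changes by $2-o(1)$ across each. So the same blow-up gives, outside a set of measure $o(1)$,
\[
R^2\int_{|x_n|<R/2}\Gamma_0(Rx',x_n)\,dx_n\ge N\sigma\,\mathcal W_j-o(1),\qquad\mathcal W_j:=\frac{16c_s}{N\sigma}R^2\sum_kd_k^{-1-p}.
\]
We set $\mathcal W_j:=0$ on the exceptional set. Apply \eqref{SZ} to $\eta(x'/R)$ times a cutoff in $x_n/R$. By \eqref{res} and the density bound, the pairs with $|x-z|\ge L$ or $d_S(x)\ge L$ contribute $O(L^{-c}R^{m-2})$ to the right hand side. Near most points of $S$ the solution is close to a horizontal layer. So, by \eqref{sigma}, the right hand side is $R^{m-2}\big(N\sigma\int|\nabla\eta|^2+o(1)\big)$. This proves \eqref{Whardy}.

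Finally,
\[
\sum_k(2k-N-1)F_k=\frac{8c_s}{p\sigma}\sum_k\ \sum_{i\le k<l}(-1)^{l-i+1}(f_l-f_i)^{-p}\le\frac{8c_s}{p\sigma}\sum_kd_k^{-p}.
\]
To see the inequality, write $x^{-p}$ as a positive superposition of the functions $e^{-\lambda x}$. The inner sum then becomes $e^{-\lambda d_k}$ times a product of two alternating sums with values in $[0,1]$. Since $d_k\le D/(N-1)$, the right hand side is at most $\frac N{2p(N-1)}R^{-2}D\,\mathcal W_j$. As $N\ge2$, \eqref{Weq} follows.
\end{proof}

\section{Proof of theorems \ref{main} and \ref{DG}}

\subsection{Solutions of finite index}\label{s:main}

We show that proposition \ref{cone} leads to a contradiction. For $x\in\Sigma$ consider the least $\ell$ such that $\mu(B_\ell(x))\ge(N-\frac12)|B'_\ell|$. Let $w(R)$ be a median of this width over $\Sigma\cap(B_{2R}\setminus B_R)$. Since $N\ge2$, the width is at least $c\rho(x)$. So \eqref{Vr} gives
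\begin{equation}\label{wlow}
w(R)\ge cR^\alpha .
\end{equation}
We claim that there are $\Lambda>1$ and $\beta<\alpha$ such that $w(\Lambda R)\le\Lambda^\beta w(R)$ for all large $R$. This is incompatible with \eqref{wlow}.

It suffices to prove the claim along a sequence $R=R_j$ as in section 6. Take $\Omega=\{1/8<|x'|<8\Lambda\}$, and divide $d_k$ and $D$ by $w_j:=w(R)$. By lemma \ref{graphs}, the width is comparable to $w_jD$ at typical points. Subtracting the mean curvature equations of consecutive graphs,
\begin{equation}\label{gap}
\dv(a_k\nabla d_k)=\frac{R^2}{w_j}(H_{k+1}-H_k)\quad\text{in }\{\zeta>0\},
\end{equation}
where $a_k\to I$ uniformly. On $\{d_k\le L\}$ the right hand side is bounded in $L^1$, because $|\vec H|\le C\rho V$ and $\rho\le CLw_j$. Testing with $\zeta^2\eta^2(L-d_k)_+$, we see that $\zeta\min\{d_k,L\}$ is bounded in $H^1_{loc}(\Omega)$ for every $L$. So, along a subsequence, $D$ converges a.e.\ to some $D_\infty:\Omega\to[0,\infty]$, with weak convergence of the truncations.

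Add the equations \eqref{gap} with weights $k(N-k)$. Test with $\zeta^2\eta^2\psi(D)$, where $\psi(D):=\big(\frac1{D+\ep}-\frac1L\big)_+$. The terms with $\nabla\zeta$ and with $a_k-I$ tend to zero. Since $D\psi(D)\le1$, proposition \ref{inter} and lower semicontinuity give
\[
\int_{\{D_\infty+\ep<L\}}\frac{|\nabla D_\infty|^2}{(D_\infty+\ep)^2}\,\eta^2-2\int\psi(D_\infty)\,\eta\,\nabla\eta\cdot\nabla D_\infty\le\frac1p\int|\nabla\eta|^2 .
\]
Thus the gradient of $\log\min\{D_\infty+\ep,L\}$ is locally bounded in $L^2$, uniformly in $\ep$ and $L$. By the choice of $w_j$, each of the inequalities $D_\infty\le C$ and $D_\infty\ge c$ holds on at least half of $B_2'\setminus B_1'$. Hence $\lambda:=\log D_\infty$ belongs to $H^1_{loc}(\Omega)$. Letting $\ep\to0$ and $L\to\infty$, we obtain
\begin{equation}\label{final}
\int|\eta\nabla\lambda-\nabla\eta|^2\le\Big(1+\frac1p\Big)\int|\nabla\eta|^2 .
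\end{equation}

Let $\bar\lambda(r)$ be the spherical mean of $\lambda$. Take $\eta=|x'|^{1-m/2}$ for $1\le|x'|\le\Lambda$, cut off in the two adjacent dyadic annuli. By Jensen's inequality, \eqref{final} yields
\[
\Big(\frac{\bar\lambda(\Lambda)-\bar\lambda(1)}{\log\Lambda}+\frac{m-2}2\Big)^2\le\Big(1+\frac1p\Big)\Big(\frac{m-2}2\Big)^2+\frac C{\log\Lambda}.
\]
Inequality \eqref{final} also gives $\int_{B'_{2r}\setminus B'_r}|\nabla\lambda|^2\le Cr^{m-2}$ for $r=1$ and $r=\Lambda$. So $|\lambda-\bar\lambda(r)|\le C$ on three quarters of each of these annuli, with $C$ independent of $\Lambda$. It follows that $\limsup\log\big(w(\Lambda R)/w(R)\big)\le\beta_0\log\Lambda+C\sqrt{\log\Lambda}$, where
\[
\beta_0:=\frac{m-2}2\Big(\sqrt{1+1/p}-1\Big)\le\frac2{p+\sqrt{p^2+p}}<\frac2{p+1}=\alpha .
\]
Here we used $m\le6$. Taking $\beta\in(\beta_0,\alpha)$ and $\Lambda$ large proves the claim, and with it theorem \ref{main}. \qed

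\subsection{Monotone solutions}

We follow the reduction of \cite{AAC,JM}. Adding dummy variables, we may assume $n=8$. Since $\partial_nu$ is a positive solution of the linearized equation, $u$ is stable. Its limits $u^\pm$ as $x_n\to\pm\infty$ are stable solutions in $\R^7$. By theorem \ref{main}, each of them is $\pm1$ or a layer.

A monotone solution whose limits minimize $F$ in every ball is itself a minimizer. Indeed, let $v$ minimize $F$ in a ball with exterior datum $u$. We have $F[\min\{v,u^+\}]+F[\max\{v,u^+\}]\le F[v]+F[u^+]$, and similarly for $u^-$. So we may assume $u^-\le v\le u^+$. The function $v$ is continuous, and these inequalities are strict by the strong maximum principle. Then $u(\cdot+te_n)\ge v$ for large $t$, and the strong maximum principle lets us decrease $t$ to $0$. Thus $v\le u$, and in the same way $v\ge u$. We apply this first to the layers, whose limits are $\pm1$, and then to $u$.

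By \cite{SV}, the rescalings $u(R\,\cdot)$ converge along a sequence to $1_E-1_{E^c}$, where $E$ minimizes the perimeter and $0\in\partial E$, and their zero sets converge locally uniformly to $\partial E$. After a second blow-down and a diagonal argument, we may assume that $E$ is a cone. It satisfies $\partial_n1_E\ge0$, and in $\R^8$ such a minimizing cone is a half-space \cite{Gi}. Theorem \ref{savin} shows that $u$ depends on only one variable. Being stable and not constant, it is a layer. \qed

\end{document}
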